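\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{tikz}
\usepackage{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eqd}{\mathrm{eq}}
\newcommand{\ud}{\mathrm{ud}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Repeated distances on convex polygons and curves]{Repeated distances on convex polygons\\ and convex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct convex $n$-gons in which every vertex has $\Omega(\log n)$ other vertices equidistant from it, and convex $n$-gons in which every boundary point is the center of a circle that crosses the boundary $\Omega(n)$ times. The second construction disproves a conjecture of B\'ar\'any and Rold\'an-Pensado. We also show that a convex $n$-gon can have $(\frac12-o(1))\,n\log_2\log_2 n$ unit distances.
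\end{abstract}

\maketitle

\section{Introduction}

A finite subset of the plane is \emph{convexly independent} if each of its points is a vertex of its convex hull. It is an old question how strongly convexity limits the repetition of distances. In his 1946 paper on distances, Erd\H{o}s~\cite{erdos46} conjectured that every convex polygon has a vertex from which no three other vertices are equidistant. He also conjectured that every closed convex curve has a point such that each circle centered there meets the curve at most twice. Both statements have small counterexamples, and the question became whether they hold with larger constants.

In the same spirit, Erd\H{o}s and Moser~\cite{erdos_moser} asked for the maximum number $\ud(n)$ of unit distances among the vertices of a convex $n$-gon, which was conjectured to be linear. Edelsbrunner and Hajnal~\cite{edelsbrunner_hajnal} showed that $\ud(n)\ge 2n-7$, and F\"uredi~\cite{furedi} that $\ud(n)=O(n\log n)$ (see Aggarwal~\cite{aggarwal} for a better constant). Tiwary~\cite{tiwary} extended the upper bound to all convexly independent subsets of a Minkowski sum of two convex $n$-gons. Skomra and Thomass\'e~\cite{skomra_thomasse} proved that this extension is sharp, and asked whether their construction can be realized with Euclidean distances.

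We begin with the first question of Erd\H{o}s. Let $\eqd(n)$ be the largest $k$ such that, in some convex polygon with at most $n$ vertices, every vertex is the center of a circle through $k$ other vertices. The radius may depend on the vertex. Danzer showed that $\eqd(9)\ge3$ (see~\cite{erdos87}), and Fishburn and Reeds~\cite{fishburn_reeds} found a $20$-gon for $k=3$ with a common radius. Whether $k=4$ is possible was still listed as open in late 2025~\cite[Problem~6.53]{ggtw}. The closest earlier work known to us is a 2026 announcement by Kruer, Kohlmeyer, and Price~\cite{kkp}, which we quote from memory and have not been able to consult. As we recall it, it gives $\ud(n)\ge(\frac14-o(1))\,n\log_2\log_2n$. Passing to a subgraph of large minimum degree, such a bound yields $\eqd(n)=\Omega(\log\log n)$. Our main result is exponentially stronger.

\begin{theorem}\label{th:main}
For every $k\ge1$ there is a convex polygon with fewer than $64^k$ vertices in which every vertex has $k$ other vertices equidistant from it. Hence $\eqd(n)=\Omega(\log n)$.
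\end{theorem}

By F\"uredi's theorem, no construction with a common radius can exceed this order.

The question about curves is different, because all the points of the curve must now be centers. For a convex body $K\subset\R^2$ (a compact convex set with nonempty interior), let $N(K)$ be the least $N$ for which there is a point $q\in\partial K$ such that every circle centered at $q$ meets $\partial K$ in at most $N$ points. B\'ar\'any and Rold\'an-Pensado~\cite{barany_roldan} proved that $N(K)$ is always finite, found a body with $N(K)=6$, and conjectured that $N(K)$ is bounded by an absolute constant. We disprove this conjecture.

\begin{theorem}\label{th:curve}
For every $m\ge1$ there is a convex polygon $K$ with $6m+6$ vertices such that $N(K)\ge 2m$. The same inequality holds for every convex body sufficiently close to $K$ in the Hausdorff metric.
\end{theorem}

In particular, there are smooth and strictly convex counterexamples. Since a circle meets the boundary of an $n$-gon at most $2n$ times, the maximum of $N(K)$ over convex polygons with at most $n$ vertices is $\Theta(n)$. The polygons in both theorems are close to an isosceles right triangle. For curves, a very special shape is unavoidable.

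\begin{theorem}\label{th:local}
If a convex body $K_0$ is not a polygon with at most six vertices, then $N$ is bounded on a Hausdorff neighborhood of $K_0$.
\end{theorem}

Finally, we give a short proof that the Erd\H{o}s--Moser conjecture fails. We claim no priority over~\cite{kkp} for the disproof or for the order of the bound. Our constant is twice the one recalled above.

\begin{theorem}\label{th:unit}
We have $\ud(n)\ge\frac12\,n\log_2\log_2n-O(n\log\log\log n)$.
\end{theorem}

None of the proofs relies on the results quoted in this section. We write $[n]$ for $\{1,\dots,n\}$.

\section{Proof of the main theorem}

We identify the plane with $\mathbb{C}$. If $\pi_1,\dots,\pi_k$ lie on a circle centered at $1$, then $z\pi_1,\dots,z\pi_k$ are equidistant from $z$ for every $z$. The same $k$ numbers can therefore be used at all the vertices, and we look for a polygon made of subset products of $O(k)$ complex numbers. Convexity will come from the following condition on their suitably rescaled logarithms.

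\begin{definition}
Let $\beta>0$. A finite family of vectors of $\R^2$ is \emph{$\beta$-flat} if $|y|<\beta x^2$ for every linear combination $(x,y)$ of these vectors with coefficients in $\{-1,0,1\}$, not all zero.
\end{definition}

We first describe the construction informally. The polygon consists of three tiny clusters near the vertices $1,\mu,\mu^2$ of an acute triangle, as in Figure~\ref{fig:triangle}. Each cluster is perpendicular to the side that arrives at it, and the circles centered in one cluster pass through points of the next. In logarithmic coordinates these circles look like parabolas.

A point of a cluster is indexed by two sets $A$ and $B$ of factors. Along each of the first two sides we add one element to $A$, and we have at least $k$ ways of doing so. To return to the first cluster we must remove two elements. The points obtained in this way do not lie on the right parabola, so we correct them by extra factors, which are recorded in $B$. Each correction works with both signs, so it can be either added to $B$ or removed from $B$. When the angle at $\mu^2$ is almost right, the third parabola is almost a line. The corrections are then long and almost horizontal, and they do not spoil convexity.

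\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=0.9]
\coordinate (a) at (3,0);
\coordinate (b) at (-1.5,1.64);
\coordinate (c) at (-0.15,-1.64);
\draw[dashed,->,shorten >=4pt] (a) -- (b);
\draw[dashed,->,shorten >=4pt] (b) -- (c);
\draw[dashed,->,shorten >=4pt] (c) -- (a);
\draw[ultra thick] (3.18,-0.36) -- (2.82,0.36);
\draw[ultra thick] (-1.64,1.26) -- (-1.36,2.02);
\draw[ultra thick] (-0.52,-1.79) -- (0.22,-1.49);
\fill (0,0) circle (0.05) node[right]{$0$};
\node at (3.35,0.15) {$1$};
\node at (-1.9,1.8) {$\mu$};
\node at (0,-2.1) {$\mu^2$};
\node at (1.2,1.2) {add one};
\node at (-1.8,-0.1) {add one};
\node at (2.4,-1.2) {remove two};
\end{tikzpicture}
\caption{The three clusters. Arrows go from the centers to the points on their circles.}\label{fig:triangle}
\end{figure}

We now turn to the formal proof. Fix $k\ge1$ and put $d\coloneqq2k-1$. For $0<\eta<\frac12$ we write $a\coloneqq\frac12-\eta$ and $\beta\coloneqq1-\eta$. The first lemma solves the problem for parabolas.

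\begin{lemma}\label{le:model}
There exist $\eta\in(0,\frac12)$, $c\in\R$, and a $\beta$-flat family of vectors $p_1,\dots,p_{2d},q_1,\dots,q_d$ such that
\begin{enumerate}
\item for $j\in[2d]$, the point $p_j$ lies on the parabola $y+ax^2=0$;
\item for $j\in[d]$, both points $-p_{2j-1}-p_{2j}\pm q_j$ lie on the parabola $y+\eta x^2=c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s_j\coloneqq5^{-j}$. For $j\in[d]$, put $u_j\coloneqq s_{2j-1}+s_{2j}$ and $v_j\coloneqq s_{2j-1}^2+s_{2j}^2$. Choose $C>1$ such that
\begin{equation}\label{eq:generic}
\sum_{j=1}^d f_j\sqrt{C-v_j}\ne0\qquad\text{for all nonzero } f\in\{-1,0,1\}^d .
\end{equation}
Such a number exists. Indeed, the $v_j$ are distinct, and if $v$ is the largest $v_j$ with $f_j\ne0$, then the sum is an analytic function of $C\in(v,\infty)$ whose derivative is unbounded near $v$. It therefore has at most countably many zeros.

For small $\eta>0$, define $c\coloneqq aC$ and
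\[
p_j\coloneqq(s_j,-as_j^2),\qquad g_j\coloneqq\sqrt{\frac{a(C-v_j)}{\eta}-u_j^2},\qquad q_j\coloneqq(g_j,2\eta u_jg_j).
\]
The first property is clear. The second one follows from
\[
av_j\pm2\eta u_jg_j+\eta(-u_j\pm g_j)^2=av_j+\eta(u_j^2+g_j^2)=aC .
\]
It remains to check flatness. Let $(x,y)=\sum e_jp_j+\sum f_jq_j$ be one of the finitely many combinations in the definition, and let $\eta\to0^+$. We have $\sqrt\eta\,g_j\to\sqrt{(C-v_j)/2}$, so $y$ stays bounded. If $f\neq0$, then $|x|\to\infty$ by~\eqref{eq:generic}. If $f=0$ and $j$ is the first index with $e_j\ne0$, then $|x|\ge\frac34s_j$ and $|y|\le\frac{25}{48}s_j^2$, so $|y|\le\frac{25}{27}x^2$ and $x\neq 0$. Since $\beta\to1$, in both cases we have $|y|<\beta x^2$ for sufficiently small $\eta$.
\end{proof}

We fix these data for the rest of the section. Let $r\coloneqq1/(4a)>\frac12$, let $\mu$ be a complex number with $\re\mu=-\frac12$ and $|\mu|^2=r$, and put
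\[
\nu\coloneqq\mu^{-1}-1,\qquad Z(z)\coloneqq\frac{z-1}{\nu}.
\]
We have $\re\mu^{-1}=-2a$, and hence $\re\nu=-2\beta$. Moreover, $1+\mu=-\bar\mu$ and $\mu-1=-\mu\nu$. It follows that
\begin{equation}\label{eq:triangle}
Z(\mu^{-1})=1,\qquad Z(\mu^2)=r,\qquad Z(\mu)=-\mu,\qquad Z(\mu^{-2})=1+\mu^{-1}.
\end{equation}
The real parts of these four numbers are $1$, $r$, $\frac12$, and $2\eta$. All of them are positive.

For real $\eps$, consider the map
\[
E_\eps(x,y)\coloneqq\exp\bigl(\nu(\mathrm{i}\eps x+\eps^2y)\bigr),
\]
which turns sums of vectors into products of complex numbers. Expanding the exponential gives $Z(E_\eps(x,y))=\mathrm{i}\eps x+\eps^2(y-\nu x^2/2)+O(\eps^3)$. Thus, uniformly for bounded $(x,y)$,
\begin{equation}\label{eq:expansion}
\begin{aligned}
\re Z(E_\eps(x,y))&=\eps^2(y+\beta x^2)+O(\eps^3),\\
\im Z(E_\eps(x,y))&=\eps x+O(\eps^2).
\end{aligned}
\end{equation}
The next lemma replaces the two parabolas by exact circles.

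\begin{lemma}\label{le:exact}
For sufficiently small $\eps>0$ there are vectors $p_j(\eps)$ and $q_j(\eps)$, tending to $p_j$ and $q_j$ as $\eps\to0^+$, such that
\begin{enumerate}
\item the $2d$ points $E_\eps(p_j(\eps))$ lie on one circle centered at $\mu^{-1}$;
\item the $2d$ points $E_\eps\bigl(-p_{2j-1}(\eps)-p_{2j}(\eps)\pm q_j(\eps)\bigr)$ lie on one circle centered at $\mu^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\rho>0$, let
\[
\Phi_\rho(\eps;x,y)\coloneqq\frac{\rho^2-|Z(E_\eps(x,y))-\rho|^2}{2\rho\eps^2}.
\]
The numerator is real analytic in $(\eps,x,y)$. By~\eqref{eq:expansion}, the quotient extends analytically to $\eps=0$, where it equals $y+(\beta-\frac1{2\rho})x^2$. In particular,
\[
\Phi_1(0;x,y)=y+ax^2,\qquad \Phi_r(0;x,y)=y+\eta x^2 .
\]
The map $Z$ is a similarity that sends $\mu^{-1}$ to $1$ and $\mu^2$ to $r$. It is therefore enough to solve
\[
\Phi_1(\eps;p_j(\eps))=0,\qquad \Phi_r\bigl(\eps;-p_{2j-1}(\eps)-p_{2j}(\eps)\pm q_j(\eps)\bigr)=c .
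\]
Lemma~\ref{le:model} gives a solution for $\eps=0$. Since $\partial\Phi_1/\partial y=1$ at $\eps=0$, the implicit function theorem gives smooth solutions $p_j(\eps)$ of the first equations, with unchanged first coordinates. For each $j\in[d]$, we are left with two equations in the two coordinates of $q_j(\eps)$. Their Jacobian determinant at $\eps=0$ is
\[
\det\begin{bmatrix}2\eta(g_j-u_j)&1\\2\eta(g_j+u_j)&-1\end{bmatrix}=-4\eta g_j\ne0,
\]
so the implicit function theorem applies again.
\end{proof}

We can now define the polygon. An \emph{index of level} $l\in\{0,1,2\}$ is a pair $(A,B)$, where $A\subseteq[2d]$ misses exactly $k+1-l$ elements of $[2d]$ and $B\subseteq[d]$ is arbitrary. To such an index we associate the point
\[
z_\eps(A,B)\coloneqq\mu^l\,E_\eps\Bigl(\sum_{j\in A}p_j(\eps)+\sum_{j\in B}q_j(\eps)\Bigr).
\]

\begin{lemma}\label{le:convex}
For sufficiently small $\eps>0$, the points $z_\eps(A,B)$ are distinct and convexly independent.
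\end{lemma}

\begin{proof}
Fix an index $(A,B)$ of level $l$. Let $z\coloneqq z_\eps(A,B)$ and $(x,y)\coloneqq\sum_{j\in A}p_j+\sum_{j\in B}q_j$, and consider the real affine function
\[
F_\eps(w)\coloneqq\re Z(\mu^{-l}w)-2\beta\eps x\,\im Z(\mu^{-l}w).
\]
Let $z'$, $l'$, and $(x',y')$ correspond to another index. It is enough to prove that $F_\eps(z')>F_\eps(z)$ for small $\eps$. If $l'\ne l$, then $F_\eps(z')-F_\eps(z)$ tends to $\re Z(\mu^{l'-l})$, which is positive by~\eqref{eq:triangle}. If $l'=l$, then~\eqref{eq:expansion} gives
\[
F_\eps(z')-F_\eps(z)=\eps^2\bigl(y'-y+\beta(x'-x)^2+o(1)\bigr),
\]
and $y'-y+\beta(x'-x)^2>0$ by flatness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $\eps$ small enough for Lemmas~\ref{le:exact} and~\ref{le:convex}. The points $z_\eps(A,B)$ are the vertices of a convex polygon, and there are at most $2^{3d}<64^k$ of them. Let $z=z_\eps(A,B)$ be a vertex of level $l$.

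If $l\in\{0,1\}$, then at least $k$ elements $j\in[2d]$ lie outside $A$. For each of them, $(A\cup\{j\},B)$ is an index of level $l+1$, and
\[
|z_\eps(A\cup\{j\},B)-z|=|\mu z|\cdot\bigl|E_\eps(p_j(\eps))-\mu^{-1}\bigr| .
\]
If $l=2$, then $A$ misses only $k-1$ elements, so it contains at least $d-(k-1)=k$ of the pairs $\{2j-1,2j\}$. For each of them, $(A\setminus\{2j-1,2j\},B\mathbin{\triangle}\{j\})$ is an index of level $0$. The distance from the corresponding vertex to $z$ is
\[
|\mu^{-2}z|\cdot\bigl|E_\eps\bigl(-p_{2j-1}(\eps)-p_{2j}(\eps)\pm q_j(\eps)\bigr)-\mu^2\bigr|,
\]
with the minus sign when $j\in B$. In both cases, Lemma~\ref{le:exact} shows that the distance does not depend on $j$.
\end{proof}

\section{Proofs of the theorems on convex curves}

For Theorem~\ref{th:curve} we start again from an acute triangle. We cut off each corner by a short broken line, almost perpendicular to the outgoing side. This broken line is crossed many times by circles centered in a thin strip along that side. B\'ar\'any and Rold\'an-Pensado~\cite{barany_roldan} already modified acute triangles so that most boundary points are centers of circles with many crossings. The difficulty is to deal with the modified corners themselves.

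A cut of size $\delta$ takes care of a strip of width much smaller than $\delta$, and this strip must contain the next cut. So the cuts have to shrink as we go around the triangle, which seems impossible. However, at an almost right angle the cut is almost parallel to the incoming side, and a large cut fits into a very thin strip. This closes the cycle. The crossings are provided by the following lemma.

\begin{lemma}\label{le:chord}
Let $0<s<t\le1$, and let $q=(\xi,\zeta)$ satisfy $40s/t\le\xi\le2$ and $|\zeta|<s/4$. Consider the circle centered at $q$ that passes through the origin. Then the points $(s^2/8,s)$ and $(t^2/8,t)$ are strictly outside this circle, and some point of the segment between them is strictly inside.
\end{lemma}

\begin{proof}
The function $\Pi(x,y)\coloneqq x^2+y^2-2\xi x-2\zeta y$ is positive outside the circle and negative inside. For $y\in\{s,t\}$ we have
\[
\Pi(y^2/8,y)>y^2-y^2/2-sy/2\ge0 .
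\]
The assumptions give $t\ge20s$, so the segment contains a point $(x,2s)$. Its first coordinate is $x=s(t+2s)/8$, and $st/8\le x\le st/4\le\xi$. Hence $x^2-2\xi x\le-\xi x\le-5s^2$, and $\Pi(x,2s)<-5s^2+4s^2+s^2=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:curve}]
Put $\sigma\coloneqq100^{-m}/10$. Take a triangle $w_0w_1w_2$ with $|w_2-w_0|=|w_2-w_1|=1$ whose angle at $w_2$ has cotangent $\sigma^3$. Indices are taken modulo $3$, and $c_i$ denotes the cotangent of the angle at $w_i$. We have $\frac12<c_0=c_1<1$, and all side lengths lie in $[1,\frac32]$. Let
\[
\delta_2\coloneqq\sigma^3,\qquad\delta_0\coloneqq\sigma^4,\qquad\delta_1\coloneqq\sigma^5,\qquad\kappa_i\coloneqq c_i\delta_i .
\]
For each of the three values of $i$ we have
\begin{equation}\label{eq:cycle}
\delta_i\le c_i\qquad\text{and}\qquad\kappa_i\le\sigma\delta_{i-1}.
\end{equation}

Let $(x_i,y_i)$ be the orthonormal coordinates with origin $w_i$ in which $w_{i+1}$ lies on the positive $x_i$-axis and the angle of the triangle at $w_i$ is the wedge $\{y_i\ge0,\ x_i\ge c_iy_i\}$. Put $o_i\coloneqq\kappa_i-\delta_i^2/8\in(0,\kappa_i)$. The arc
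\[
x_i=o_i+y_i^2/8,\qquad 0\le y_i\le\delta_i,
\]
joins the point $(o_i,0)$ of the side $w_iw_{i+1}$ to the point $(\kappa_i,\delta_i)$ of the side $w_{i-1}w_i$. On this arc, take the $2m+2$ points at heights $\delta_i=t_0>t_1>\dots>t_{2m}>t_{2m+1}=0$, where
\[
\frac{t_{j+1}}{t_j}=\begin{cases}1/100&\text{if }0\le j<m,\\ \kappa_i/40&\text{if }m\le j<2m.\end{cases}
\]
Cut off the corner $w_i$ along the broken line through these points. The three cuts are disjoint. On the $i$th arc, the derivative $dx_i/dy_i$ increases from $0$ to $\delta_i/4<c_i$. Hence we obtain a convex polygon $K$ with $6m+6$ vertices.

Now consider the sets
\[
R_i\coloneqq\{\tfrac12\le x_i\le2,\ |y_i|\le2\sigma\delta_i\},\qquad S_i\coloneqq\{2\kappa_i\le x_i\le2,\ y_i=0\}.
\]
For $q\in R_i\cup S_i$, we take the circle centered at $q$ through $(o_i,0)$ and apply Lemma~\ref{le:chord} with this point as the origin. If $q\in R_i$, then $\frac{40}{100}\le\xi\le2$ and $|\zeta|\le t_m/5$, so the lemma applies to each of the first $m$ edges of the cut. If $q\in S_i$, then $\kappa_i\le\xi\le2$ and $\zeta=0$, so it applies to each of the next $m$ edges. In both cases we find $2m+1$ points, in order along $\partial K$, that are alternately strictly outside and strictly inside the circle. Thus the circle meets $\partial K$ at least $2m$ times.

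We claim that these six sets cover $\partial K$. If $q\in\partial K$ lies in none of $S_0,S_1,S_2$, then for some $i$ it satisfies $0\le c_iy_i\le x_i\le2\kappa_i$. Its distance to the line $w_{i-1}w_i$ is at most $x_i-c_iy_i\le2\kappa_i$, which is at most $2\sigma\delta_{i-1}$ by~\eqref{eq:cycle}. Moreover, $|q-w_i|\le x_i+y_i\le4\delta_i<\frac12$, so $\frac12\le x_{i-1}\le2$. Hence $q\in R_{i-1}$. This proves that $N(K)\ge2m$.

By compactness, there is $\gamma>0$ such that, for every $q\in\partial K$, the circle and the $2m+1$ points can be chosen with all these points at distance more than $\gamma$ from the circle. If $K'$ is close enough to $K$, then the radial projection from a fixed interior point of $K$ is a homeomorphism $\partial K\to\partial K'$ that moves each point by less than $\gamma/2$. The alternation survives when we project the center and the points and keep the radius. Therefore $N(K')\ge2m$.
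\end{proof}

For Theorem~\ref{th:local} we count normals instead of crossings. A \emph{normal} of $K$ is a pair $(p,u)$, where $p\in\partial K$ and $u$ is a unit vector with $\langle z-p,u\rangle\ge0$ for all $z\in K$. It \emph{passes through} $q$ if $q=p+su$ for some $s\ge0$.

\begin{lemma}\label{le:normals}
At least $N(K)-1$ normals pass through every point $q\in\partial K$.
\end{lemma}

\begin{proof}
Suppose that a circle centered at $q$ contains $N$ points of $\partial K$. They cut $\partial K$ into arcs, $N-1$ of which avoid $q$. In the interior of each such arc, the distance to $q$ has a local extremum at some point $p$. Put $u\coloneqq(q-p)/|q-p|$. We show that $(p,u)$ is a normal.

Let $e_1,e_2$ be the two unit tangent vectors along which $\partial K$ leaves $p$. They bound a convex cone $T$ that contains $K-p$, and in particular $u$. As $p$ is a local extremum, the numbers $\langle e_1,u\rangle$ and $\langle e_2,u\rangle$ are both nonnegative or both nonpositive. If $e_1=-e_2$, then both vanish and $T$ is the half-plane $\langle\cdot,u\rangle\ge0$. Otherwise $T$ is generated by $e_1$ and $e_2$. The two numbers cannot then both be nonpositive, because $\langle u,u\rangle>0$. So again $\langle\cdot,u\rangle\ge0$ on $T$.
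\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
Suppose that $K_n\to K_0$ and $N(K_n)\to\infty$, and let $D$ bound the diameters of these bodies. Take a point $q_0\in\partial K_0$ with a unique supporting line. Choose coordinates such that $q_0=(0,0)$ and $K_0\subset\{y\ge0\}$. We first show that a horizontal normal of $K_0$ passes through $q_0$.

Fix $c\in(0,1)$. Near $x=0$, the lower boundaries of the $K_n$ are graphs of convex functions that converge uniformly to a function with derivative $0$ at $0$. Hence there is $\tau\in(0,c)$ such that, for large $n$, the lower boundary $\Gamma_n$ of $K_n$ over $[-\tau,\tau]$ is the graph of a $(c/2)$-Lipschitz function.

Fix such an $n$, and assume that every normal $(p,u)$ of $K_n$ passing through a point of $\Gamma_n$ has $|u_2|\ge c$. If $(p,u)$ and $(p',u')$ pass through $q,q'\in\Gamma_n$ respectively, then
\[
\det(u,q'-q)=\det(u-u',q'-p')+\det(u,p'-p),
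\]
and therefore
\[
\tfrac c2\,|q_1'-q_1|\le D|u-u'|+|p-p'| .
\]
The definition of a normal gives $\langle p-p',u'-u\rangle\ge0$, so both $|u-u'|$ and $|p-p'|$ are at most $|(p-u)-(p'-u')|$. Thus $p-u$ determines the normal, and $q_1$ is a $\Lambda$-Lipschitz function of $p-u$, with $\Lambda\coloneqq2(D+1)/c$. The points $p-u$ lie on the boundary of the Minkowski sum of $K_n$ and the unit disk, a closed curve of length at most $\pi(D+2)$. Extend the function to a $\Lambda$-Lipschitz function on this curve. By Lemma~\ref{le:normals}, it takes every value of $[-\tau,\tau]$ at least $N(K_n)-1$ times. The total variation of a continuous function is the integral of its number of preimages (Banach's indicatrix theorem), so
\[
2\tau\,(N(K_n)-1)\le\Lambda\pi(D+2).
\]
This is false for large $n$. Hence, for large $n$, some normal with $|u_2|<c$ passes through a point of $\Gamma_n$. Letting $n\to\infty$ and then $c\to0$ along subsequences, we obtain a horizontal normal $(p,u)$ of $K_0$ through $q_0$.

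We have $p\ne q_0$, since there is no vertical supporting line at $q_0$. The point $p$ lies on the $x$-axis, so $[p,q_0]\subset\partial K_0$ and $K_0$ has two perpendicular supporting lines at $p$. Thus $p$ is a corner with exterior angle at least $\pi/2$, and there are at most four such corners. The points with a unique supporting line are dense in $\partial K_0$, so $\partial K_0$ is covered by the boundary segments that start at these corners. If there are four of these corners, then $K_0$ is a rectangle. Otherwise it is a polygon with at most six sides.
\end{proof}

\section{Proof of the bound on unit distances}

For a common distance we must use rotations in place of similarities. We place points on circles centered at $0$ with radii close to $\frac12$. When two of the radii add up to slightly more than $1$, a unit segment joins the two circles at a certain small angle from the antipodal position. We make the point set almost invariant under the rotations by all these angles.

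Combining rotations about a fixed axis to create repeated distances is an idea of Erd\H{o}s, Hickerson, and Pach~\cite{ehp} and of Swanepoel and Valtr~\cite{swanepoel_valtr}, who worked on the sphere. To our recollection, rotations and the middle levels of the cube are also ingredients of~\cite{kkp}. Below, each angle is used with both signs, which gives a typical point $2k$ neighbors from a $k$-regular graph.

Fix $k\ge2$. Let $H$ be the graph whose vertices are the subsets of $[2k-1]$ of size $k-1$ or $k$, in which $A$ and $A\cup\{j\}$ are joined by an edge with \emph{label} $j$. It is $k$-regular, and its edge set $E$ satisfies $6\le|E|\le k4^k$. Put
\[
M\coloneqq(k|E|)^2,\qquad s_j\coloneqq(8M|E|+1)^{-j},\qquad \rho_A\coloneqq\frac12\pm\frac{\eps^2}8\sum_{j\in A}s_j^2,
\]
with the plus sign when $|A|=k$ and the minus sign when $|A|=k-1$. If $e=\{A,A'\}$ has label $j$, then $\rho_A+\rho_{A'}=1+\eps^2s_j^2/8$. For small $\eps>0$, define $\theta_e\in(0,\pi)$ by
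\begin{equation}\label{eq:angle}
\bigl|\rho_A+\rho_{A'}\exp(\pm\mathrm{i}\theta_e)\bigr|^2=(\rho_A+\rho_{A'})^2-4\rho_A\rho_{A'}\sin^2(\theta_e/2)=1 .
\end{equation}
We have $\theta_e=\eps s_j+O(\eps^3)$.

Fix a vertex $A_0$ of $H$. For $m\in\Z^E$, let $L_j(m)$ be the sum of $m_e$ over the edges with label $j$, and let $A(m)\coloneqq A_0\mathbin{\triangle}\{j\colon L_j(m)\text{ is odd}\}$. We call $m$ \emph{admissible} if $A(m)$ is a vertex of $H$, and in that case we put
\[
z(m)\coloneqq(-1)^{|A(m)|}\,\rho_{A(m)}\exp\Bigl(\mathrm{i}\sum_{e\in E}m_e\theta_e\Bigr).
\]
Let $V_t$ be the set of points $z(m)$ with $m$ admissible and $\|m\|_\infty\le t$. Different vectors $m$ are allowed to give the same point.

\begin{lemma}\label{le:rotations}
For sufficiently small $\eps>0$ there is $\psi_0>0$ such that every finite union of sets $\exp(\mathrm{i}\psi)V_M$ with $|\psi|<\psi_0$ is convexly independent.
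\end{lemma}

\begin{proof}
We prove that $\langle z',z\rangle<|z|^2$ for any two distinct points $z,z'$ of the union. Suppose that they come from $m$ and $m'$, and write $A\coloneqq A(m)$ and $A'\coloneqq A(m')$. If $A=A'$, then $|z|=|z'|$ and the inequality is clear. If $A\ne A'$, it is enough to treat $z=z(m)$ and $z'=z(m')$, because finitely many strict inequalities survive small rotations.

If $|A|\ne|A'|$, then $\langle z',z\rangle\to-\frac14$ as $\eps\to0^+$. Otherwise, let $j$ be the first label with $L_j(m)\ne L_j(m')$, and put $x\coloneqq\sum_l(L_l(m')-L_l(m))s_l$. The coefficients in this sum are integers of absolute value at most $2M|E|$, so $|x|\ge\frac34s_j$. The sets $A$ and $A'$ agree below $j$, so $|\rho_A-\rho_{A'}|\le\frac{\eps^2}8\cdot\frac{25}{24}s_j^2$. The angle between $z$ and $z'$ is $\eps x+O(\eps^3)$. Hence
\[
|z|-\frac{\langle z',z\rangle}{|z|}=\rho_A-\rho_{A'}+\frac{\eps^2x^2}4+O(\eps^4)\ge\Bigl(\frac{27}{192}-\frac{25}{192}\Bigr)\eps^2s_j^2+O(\eps^4),
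\]
which is positive for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:unit}]
Fix $\eps$ as in Lemma~\ref{le:rotations}. Let $m$ be admissible and let $e$ be one of the $k$ edges at $A(m)$. Changing $m_e$ by $\pm1$ gives an admissible vector $m'$ for which $A(m')$ is the other end of $e$. By~\eqref{eq:angle}, we have $|z(m')-z(m)|=1$. These $2k$ points $z(m')$ are distinct, because different edges give different radii and $0<\theta_e<\pi$. Thus every point of $V_t$ is at unit distance from at least $2k$ points of $V_{t+1}$.

Put $n_k\coloneqq(2M+1)^{|E|}$. Since $\sqrt M=k|E|\ge12$, we have $2M+1<2^{k|E|}$, and so
\[
|V_M|\le n_k<2^{M/k}\le(1+1/k)^M .
\]
As $|V_0|=1$, there is $t<M$ with $|V_{t+1}|\le(1+1/k)|V_t|$. The set $V\coloneqq V_{t+1}$ has at most $n_k$ points and at least $k|V_t|\ge(k-1)|V|$ unit distances.

Now let $n\ge kn_k$. Only finitely many rotations about $0$ send a point of $V$ into $V$, so we can take $\lceil n/|V|\rceil$ disjoint copies of $V$, rotated by angles smaller than $\psi_0$. After deleting points from one copy, we obtain $n$ convexly independent points with at least $(k-1)(n-n_k)\ge(k-2)n$ unit distances. Finally, $\log_2(kn_k)=O(k^24^k)$, so we may choose $k=\frac12\log_2\log_2n-O(\log\log\log n)$.
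\end{proof}

\section{Final remarks}

We have not determined the order of $\ud(n)$, which lies between $n\log\log n$ and $n\log n$. The proof of Theorem~\ref{th:unit} needs one rotation for each of the exponentially many edges of $H$, whereas the proof of Theorem~\ref{th:main} needs only $O(k)$ similarities. This accounts for the extra logarithm.

The loss disappears if the unit circle is replaced by a parabola. For $A\subseteq[d]$, let $x_A\coloneqq\sum_{j\in A}5^{-j}$ and $y_A\coloneqq\frac12\sum_{j\in A}25^{-j}$, and put $P_A\coloneqq(x_A,x_A^2+y_A)$ and $Q_A\coloneqq(x_A,x_A^2-y_A)$. As in Lemma~\ref{le:model}, we have $|y_A-y_{A'}|<(x_A-x_{A'})^2$ for $A\ne A'$. Hence both families are convexly independent, with a strictly supporting line of slope $2x_A$ at the point indexed by $A$. For $j\notin A$, the midpoint of $P_A$ and $Q_{A\cup\{j\}}$ is $(x,x^2)$ with $2x=2x_A+5^{-j}$, and these $d2^{d-1}$ midpoints are distinct. So the order of Tiwary's bound is attained on a parabola. Skomra and Thomass\'e~\cite{skomra_thomasse} asked for such a drawing of their own graphs, and we do not settle that question. The example does show that any improvement of the order in F\"uredi's bound must use a property of circles that parabolas lack.

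The order of $\eqd(n)$ also remains open. Choose one circle centered at each vertex of a convex $n$-gon. Two vertices lie on at most two of these circles, because their bisector contains at most two vertices. Pach and Sharir~\cite{pach_sharir} proved that $n$ points and $n$ curves have $O(n^{4/3})$ incidences when any two curves meet at most twice and any two of the points lie on at most two curves. Hence $\eqd(n)=O(n^{1/3})$. It would be interesting to know whether $\eqd(n)/\log n$ is unbounded, since this would show that free radii are more powerful than a common one.

\begin{thebibliography}{99}

\bibitem{aggarwal}
A.~Aggarwal. On unit distances in a convex polygon. \emph{Discrete Math.} 338 (2015), 88--92.

\bibitem{barany_roldan}
I.~B\'ar\'any and E.~Rold\'an-Pensado. A question from a famous paper of Erd\H{o}s. \emph{Discrete Comput. Geom.} 50 (2013), 253--261.

\bibitem{edelsbrunner_hajnal}
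H.~Edelsbrunner and P.~Hajnal. A lower bound on the number of unit distances between the vertices of a convex polygon. \emph{J. Combin. Theory Ser.~A} 56 (1991), 312--316.

\bibitem{erdos46}
P.~Erd\H{o}s. On sets of distances of $n$ points. \emph{Amer. Math. Monthly} 53 (1946), 248--250.

\bibitem{erdos87}
P.~Erd\H{o}s. Some combinatorial and metric problems in geometry. In \emph{Intuitive Geometry (Si\'ofok, 1985)}, Colloq. Math. Soc. J\'anos Bolyai 48 (1987), 167--177.

\bibitem{ehp}
P.~Erd\H{o}s, D.~Hickerson, and J.~Pach. A problem of Leo Moser about repeated distances on the sphere. \emph{Amer. Math. Monthly} 96 (1989), 569--575.

\bibitem{erdos_moser}
P.~Erd\H{o}s and L.~Moser. Problem 11. \emph{Canad. Math. Bull.} 2 (1959), 43.

\bibitem{fishburn_reeds}
P.~C. Fishburn and J.~A. Reeds. Unit distances between vertices of a convex polygon. \emph{Comput. Geom.} 2 (1992), 81--91.

\bibitem{furedi}
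Z.~F\"uredi. The maximum number of unit distances in a convex $n$-gon. \emph{J. Combin. Theory Ser.~A} 55 (1990), 316--320.

\bibitem{ggtw}
B.~Georgiev, J.~G\'omez-Serrano, T.~Tao, and A.~Z. Wagner. Mathematical exploration and discovery at scale. arXiv:2511.02864 (2025).

\bibitem{kkp}
L.~Kruer, J.~Kohlmeyer, and L.~Price. Unit distances in convex polygons. Announcement (2026). Cited from memory; the reference and its statement are unverified.

\bibitem{pach_sharir}
J.~Pach and M.~Sharir. On the number of incidences between points and curves. \emph{Combin. Probab. Comput.} 7 (1998), 121--127.

\bibitem{skomra_thomasse}
M.~Skomra and S.~Thomass\'e. Convexly independent subsets of Minkowski sums of convex polygons. \emph{Discrete Math.} 344 (2021), 112472.

\bibitem{swanepoel_valtr}
K.~J. Swanepoel and P.~Valtr. The unit distance problem on spheres. In \emph{Towards a Theory of Geometric Graphs}, Contemp. Math. 342 (2004), 273--279.

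\bibitem{tiwary}
H.~R. Tiwary. On the largest convex subsets in Minkowski sums. \emph{Inform. Process. Lett.} 114 (2014), 405--407.

\end{thebibliography}

\end{document}
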